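\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\K{{\mathbb K}}
\def\QQ{\overline{\mathbb Q}}
\def\FF{\overline{\mathbb F}_p}
\def\e{\varepsilon}
\def\l{\lambda}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hilb}{Hilb}
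\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Birational maps of threefolds]
{Zariski dense orbits and arithmetic degrees of birational maps of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zariski dense orbit conjecture for every birational self-map of a threefold over an algebraically closed field of characteristic zero. This removes the hypothesis that the first dynamical degree exceeds $1$ from a theorem of Matsuzawa and Xie. For such maps over $\QQ$, we also show that the points whose arithmetic degree is exactly the first dynamical degree are Zariski dense.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a projective variety over an algebraically closed field $k$ of characteristic zero. The Zariski dense orbit conjecture predicts that an invariant function is the only obstruction to a dense orbit. Write $k(X)^f$ for the field of invariant rational functions, and $X_f(k)$ for the set of points $x$ whose forward orbit $O_f(x)$ never meets the indeterminacy locus $I_f$.

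\begin{conjecture}[Zariski dense orbit conjecture \cite{MS,ABR}]\label{conj}
If $k(X)^f=k$, then $O_f(x)$ is Zariski dense for some $x\in X_f(k)$.
\end{conjecture}

This is known when $k$ is uncountable \cite{AC} and for birational maps of surfaces \cite{X15}. See \cite{X22} for its history, and \cite{BGRS,CLO,Li} for special classes of threefolds.

The closest earlier work relies on two growth rates. Let $L$ be an ample divisor and $d=\dim X$. The dynamical degrees of $f$ are
\[
\l_i(f)=\lim_{n\to\infty}\big(((f^n)^*L)^i\cdot L^{d-i}\big)^{1/n},\qquad 0\le i\le d,
\]
where the intersection is taken on the graph of $f^n$. They are birational invariants and form a log concave sequence \cite{Da}. We put $\l_i(f)=0$ for $i>d$. When $k=\QQ$, the arithmetic degree of $x\in X_f(\QQ)$ is
\[
\alpha_f(x)=\lim_{n\to\infty}\max\{1,h_L(f^n(x))\}^{1/n},
\]
if the limit exists \cite{KS}. The corresponding limsup is at most $\l_1(f)$ \cite[Proposition 3.11]{JSXZ}.

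Matsuzawa and Xie \cite[Theorem 1.2]{MX} proved that for each $\e>0$ the points with $\alpha_f(x)\ge\l_1(f)-\e$ are Zariski dense. Extending work of Matsuzawa and Wang \cite{MW}, they deduced Conjecture \ref{conj} for birational maps over $\QQ$ with $\l_3(f)<\l_1(f)$ \cite[Theorem 1.6]{MX}. On a threefold this condition reads $\l_1(f)>1$. Our main result removes it.

\begin{theorem}\label{main}
Let $X$ be a projective variety over an algebraically closed field $k$ of characteristic zero, and let $f\colon X\dashrightarrow X$ be a birational map. Suppose that $\dim X\le3$ or that $\l_3(f)<\l_1(f)$. Then Conjecture \ref{conj} holds for $f$. More precisely, if $k(X)^f=k$, then every non-empty open subset of $X$ contains a Zariski dense orbit $O_f(x)$ with $x\in X_f(k)$.
\end{theorem}

\begin{remark}
The essential new case is that of threefolds with $\l_1(f)=1$. It includes the zero entropy Cremona transformations of $\P^3$ and the zero entropy automorphisms of Calabi--Yau threefolds. When $\l_1(f)>1$, we only add a specialization argument to \cite{MX}.
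\end{remark}

Matsuzawa and Xie ask whether the $\e$ in their first theorem can be dropped \cite[Question 3.4]{MX}. For birational maps of threefolds it can.

\begin{theorem}\label{exact}
Let $f$ be a birational self-map of a projective variety $X$ over $\QQ$ with $1\le\dim X\le3$. Then the set
\[
\{x\in X_f(\QQ)\mid \alpha_f(x)\text{ exists and }\alpha_f(x)=\l_1(f)\}
\]
is Zariski dense in $X$.
\end{theorem}

\noindent{\bf Idea of the proof.}

When $\l_1(f)=1$, arithmetic degrees carry no information, and we first look for an invariant fibration. Suppose there is none. We construct polarizations of bounded volume that a long run of iterates changes by a factor of at most $3$. A single determinant of jets then vanishes to high order along the graphs of all these iterates. By a zero estimate, some power $X^m$ has a non-constant invariant function. This forces the degrees of the iterates to be bounded, which is an easy case.

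Among fibered threefolds one hard case remains. There $f$ moves a family of rational surfaces by isomorphisms over a translation of a curve, as the discrete Painlev\'e equations do \cite{Sa}. Modulo a prime these surfaces become periodic, and they contain points whose period is divisible by any given large prime $\ell$. If a lift of such a point had its orbit on a curve, the translation would lift along an $\ell$-power isogeny over the field of definition of the point. We choose the lift so that this is impossible.

For Theorem \ref{exact}, we use heights to find fibers of a family of surface maps on which the dynamical degree does not drop.

Several ideas come from elsewhere. Lemma \ref{diff} is a form of the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL}. That a small Seshadri constant produces a fibration is due to Nakamaye \cite{N03} and Hwang and Keum \cite{HK}; see also \cite{AI}. Lemma \ref{zero} is modeled on zero estimates for algebraic groups \cite{N07}. Using jet determinants on $X\times X$ is in the spirit of the moving-jet approach to nonvanishing (cf.\ \cite{OA}), though we use none of its results. Invariant functions on powers $X^m$ are studied by Bell, Moosa and Satriano \cite{BMS}. That a discrete Painlev\'e equation becomes integrable over finite fields was observed by Joshi and Roffelsen \cite{JR}.

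\medskip
\noindent{\bf Convention.}
\begin{itemize}
\item Varieties and subvarieties are irreducible, and so are curves unless stated otherwise. The field $k$ is algebraically closed of characteristic zero, and from now on $f$ is birational.
\item We fix an algebraically closed field $\K\supset k$ of infinite transcendence degree. A point of $X(\K)$ is \emph{generic} if it lies on no proper subvariety defined over $k$. Objects in one orbit of $\Aut(\K/k)$ are \emph{conjugate}. All generic points are conjugate. We identify generic points, and subvarieties of $X_\K$ containing one, on all birational models over $k$.
\item A \emph{class} on $X$ is an element of $\Pic(X')_\Q$ for a smooth projective model $X'$, identified with its pull-backs to higher models. Birational maps act functorially on classes. We write $D\le D'$ if $D'-D$ is represented by an effective $\Q$-divisor. If a curve $C\subset X_\K$ contains a generic point, then $f^*D\cdot C=D\cdot f(C)$, and $D\le D'$ implies $D\cdot C\le D'\cdot C$. The sum of the pull-backs of $D$ to $X^m$ is $D^{\boxplus m}$.
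\item \emph{Siu's inequality} says that $A-B$ is big if $A,B$ are nef and $(A^d)>d(A^{d-1}\cdot B)$ \cite[Theorem 2.2.15]{La}.
\item When we require an orbit to lie in an open set $U$, we first shrink $U$ so that it is smooth and $f|_U$ is an open immersion.
\end{itemize}

\section{Orbit closures and extensions of bounded degree}

Suppose $O_f(x)\subset U$. Then $f$ permutes the components of maximal dimension of $\overline{O_f(x)}$. Their union contains some $f^n(x)$. Since $f$ is a local isomorphism along the orbit, it contains the whole orbit. So $\overline{O_f(x)}$ is pure dimensional, and $f$ permutes its components.

We recall three known facts.

\begin{enumerate}
\item[(A)] If $k(X)^f=k$, there are only finitely many hypersurfaces whose components are permuted by $f$ (\cite[Theorem B]{Ca}, \cite[Corollary 1.3]{BMT}). Hence, for $U$ small enough, an orbit in $U$ whose closure has dimension at least $\dim X-1$ is dense.
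\item[(B)] Suppose $k$ has finite transcendence degree over $\Q$, and $U\subset X$ is open and non-empty. There are an embedding $k\subset\C_p$ for some prime $p$, a non-empty $p$-adic open set $V\subset U(\C_p)$, and $n_0\ge1$ with the following property. For $x\in V$ we have $O_f(x)\subset U$, and $n\mapsto f^{n_0n}(x)$ extends analytically to the closed unit disc \cite[Proposition 3.24]{X22}. In particular $O_{f^{n_0}}(x)$ has irreducible closure. It follows that, for any $k$, the set $U$ contains the orbit of a $k$-point.
\item[(C)] If $k(X)^f=k$, then for every $a\ge1$ the $f^a$-orbit of a generic point is dense in $X_\K$ (cf.\ \cite{AC}). Indeed, $f^a$ has no non-constant invariant function either. So Casorati's criterion gives $\det(u_i\circ f^{aj})_{1\le i,j\le n}\neq0$ for all $k$-linearly independent $u_1,\dots,u_n\in k(X)$.
\end{enumerate}

\begin{definition}
We say that $f$ has \emph{property {\rm(D)}} if there is a non-empty open $U\subset X$ such that every orbit of a $k$-point contained in $U$ is Zariski dense.

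A \emph{quotient} of $f$ is a dominant rational map $\pi\colon X\dashrightarrow Y$ with geometrically irreducible generic fiber $S$, together with a birational self-map $g$ of $Y$ such that $\pi f=g\pi$. If $r=\dim S\ge1$, we put
\[
\deg_\pi(f^n)=\big((f^n)^*L\cdot L^{r-1}\big)_S .
\]
We say that $f$ is \emph{primitive} if it has no quotient with $0<\dim Y<\dim X$.
\end{definition}

Property (D) is birationally invariant, and by (B) it implies the conclusion of Theorem \ref{main}. Primitivity means that no $f^*$-stable field between $k$ and $k(X)$ has transcendence degree strictly between $0$ and $\dim X$. By Siu's inequality, the growth rate of $\deg_\pi(f^n)$ does not depend on the nef and big class $L$.

\begin{lemma}\label{bounded}
Suppose $k(X)^f=k$. Let $\pi\colon(X,f)\dashrightarrow(Y,g)$ be a quotient with $\dim Y<\dim X$, where $Y$ is a point or $g$ has property {\rm(D)}. If $\deg_\pi(f^n)$ is bounded for $n\ge0$, then $f$ has property {\rm(D)}. This applies in particular when $\dim Y=\dim X-1$.
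\end{lemma}

\begin{proof}
We may assume that $X\subset\P^N$ is smooth, $L=\mathcal O(1)$, and $\pi$ is a morphism. Put $E=k(Y)$. The maps $f^n|_S\colon S\dashrightarrow X_E$ are given by linear systems of bounded degree. An effective divisor of degree at most $c$ on $S$ is contained in a member of $|cL|$, as one sees from a finite linear projection to $\P^r$. So there is a $c$ such that each $f^n|_S$ is given by a tuple $a_n\in H^0(S,cL)^{N+1}$.

Let $T$ be the Zariski closure of $\{a_n\}$ in this affine space over $E$. By (C), there is a component $T_0$ of $T$ such that
\[
T_0\times S\dashrightarrow X_E\times S,\qquad (a,z)\mapsto(a(z),z),
\]
is dominant. Fix a $k$-embedding $E\subset\K$. By Chevalley's theorem there is a non-empty open $U\subset X$ such that, for every $z\in S(\K)$ lying in $U$, the map $a\mapsto a(z)$ is a dominant rational map from $(T_0)_\K$ to $X_\K$. For such $z$, those points $a_n(z)$ that are defined are dense in $X_\K$.

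Shrink $U$ so that all $g$-orbits in $\pi(U)$ are dense. If $O_f(x)\subset U$, then $Z=\overline{O_f(x)}$ dominates $Y$. So some $z\in S(\K)$ is a generic point of a component of $Z$. This point lies in $U$, and all $f^n(z)$ are defined and lie in $Z$. Thus $Z=X$.

Finally, if $r=1$ then $\deg_\pi(f^n)$ is constant.
\end{proof}

\section{Multiplicities of divisors at generic points}

In this section $X$ is smooth and projective of dimension $d\ge1$, and $D\in\Pic(X)_\Q$ is nef and big. For a generic point $x$, put
\[
\e(D)=\inf_{x\in C\subset X_\K}\frac{D\cdot C}{\mult_xC}.
\]
This Seshadri constant is independent of $x$ and of the model, and $0<\e(D)\le(D^d)^{1/d}$. Projecting a curve to a factor shows that $\e(D^{\boxplus m})\ge\e(D)$.

\begin{lemma}\label{diff}
Let $G\sim_\Q D$ be an effective $\Q$-divisor on $X_\K$, and let $C\subset X_\K$ be a curve containing a generic point. If $G$ has multiplicity at least $a$ at distinct points $z_1,\dots,z_l\in C$, then
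\[
\mult_CG\ge a-\frac{D\cdot C}{\sum_i\mult_{z_i}C}.
\]
\end{lemma}

\begin{proof}
Write $nG=\operatorname{div}(s)$ with $s\in H^0(X,nD)\otimes_k\K$. A $k$-derivation $\partial$ of $\K$ acts on this space. In a trivialization defined over $k$ it acts as a derivation of $\mathcal O_{X_\K}$. So it lowers the multiplicity at any point by at most one.

The local ring $(R,\mathfrak m,\kappa)$ of $X_\K$ along $C$ is a localization of $k(X)\otimes_k\K$. Since $\kappa$ is separable over $k(X)$, the map
\[
\mathfrak m/\mathfrak m^2\longrightarrow\Omega_{R/k(X)}\otimes_R\kappa=\Omega_{\K/k}\otimes_\K\kappa
\]
is injective. Hence the linear forms on $\mathfrak m/\mathfrak m^2$ induced by the $\partial$ span its dual. On initial forms, $\partial$ acts as the corresponding directional derivative. Therefore, if a section has order $b\ge1$ along $C$, some $\partial$ lowers this order to $b-1$.

Put $b=n\mult_CG$. After $b$ such steps we have a section of $nD$ that does not vanish on $C$ and has multiplicity at least $na-b$ at each $z_i$. Thus $nD\cdot C\ge(na-b)\sum_i\mult_{z_i}C$.
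\end{proof}

\begin{lemma}\label{sweep}
Let $W\subset X_\K$ be a subvariety containing a generic point $z$ of $X$, and let $C$ be a curve through $z$. There are a subvariety $W'\supset W\cup C$ and a set of conjugates $(z',C')$ of $(z,C)$ such that the points $z'$ form a dense subset of $W$ and the union of the curves $C'$ is a dense subset of $W'$.
\end{lemma}

We say that $W'$ is obtained by \emph{sweeping} $W$ with $(z,C)$.

\begin{proof}
Let $T\subset X\times\Hilb(X)$ be the $k$-variety with generic point $(z,[C])$. Shrink $T$ so that $T\to X$ is flat and all the curves it parametrizes are integral. Let $T'$ be a component of $T_\K\times_{X_\K}W$ through $(z,[C])$. It dominates $W$ by flatness. It contains a generic point of $T$, so such points are dense in it, and they are conjugates of $(z,[C])$. The universal curve over $T'$ is irreducible. Let $W'$ be the closure of its image.
\end{proof}

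\begin{lemma}\label{gap}
If $f$ is primitive and $f^*D\le3D$, then $(D^d)^{1/d}\le2\cdot3^{d-1}d\,\e(D)$.
\end{lemma}

\begin{proof}
For $r>0$ and generic $z$, let $\mathcal C_r(z)$ be the set of curves $C\ni z$ with $D\cdot C\le r\mult_zC$. Call a closed subset $W\subset X_\K$ \emph{$r$-closed} if it contains all curves of $\mathcal C_r(z)$ whenever it contains the generic point $z$ of $X$. For generic $x$, let $W_r(x)$ be the smallest $r$-closed set containing $x$.

Start with $W^0=\{x\}$. If $W^i$ is not $r$-closed, sweep it with a pair $(z,C)$ such that $C\in\mathcal C_r(z)$ and $C\not\subset W^i$. The result $W^{i+1}$ has larger dimension and still lies in $W_r(x)$. So $W^i=W_r(x)$ for some $i\le d$. In particular $W_r(x)$ is irreducible. Applying Lemma \ref{diff} at each step gives
\begin{equation}\label{loss}
\mult_{W_r(x)}G\ge\mult_xG-dr
\end{equation}
for every effective $G\sim_\Q D$.

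The dimension $\delta(r)$ of $W_r(x)$ does not depend on $x$. Hence, for generic $z$, we have $z\in W_r(x)$ if and only if $W_r(z)=W_r(x)$. Also $W_r(x)$ is fixed by $\Aut(\K/k(x))$, so it is defined over $k(x)$. Thus $x\mapsto[W_r(x)]$ is a rational map $q_r\colon X\dashrightarrow\Hilb(X)$ over $k$ whose general fibers have dimension $\delta(r)$.

Since $f^*D\le3D$, the map $f$ sends $\mathcal C_r(z)$ into $\mathcal C_{3r}(f(z))$. Therefore $f(W_r(x))\subset W_{3r}(f(x))$. If $\delta(r)=\delta(3r)$, it follows that $f(W_r(x))=W_r(f(x))$. Then $q_r$ and $q_r\circ f$ define the same subfield of $k(X)$, and primitivity gives $\delta(r)\in\{0,d\}$.

As $\delta(2\e(D))\ge1$, we conclude that $\delta(r)=d$ for $r=2\cdot3^{d-1}\e(D)$. By \eqref{loss}, $\mult_xG\le dr$ for every $G$. On the other hand, counting sections gives a $G$ with $\mult_xG\ge a$ for any $a<(D^d)^{1/d}$.
\end{proof}

\begin{lemma}[Zero estimate]\label{zero}
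Let $J\ge1$ be an integer and $0<\gamma\le1$. Suppose that $k(X)^f=k$, that $\e(D)\ge1$, and that $(f^j)^*D\le3D$ for $|j|\le dJ$. Let $x$ be generic. If an effective $G\sim_\Q D$ on $X_\K$ has multiplicity at least $\gamma$ at $f^j(x)$ for all $0\le j\le dJ$, then
\[
J\le(4d/\gamma)^d(D^d).
\]
\end{lemma}

\begin{proof}
Put $\eta=\gamma/4d$, and suppose $J\eta^d>(D^d)$. The points $f^j(x)$, $0\le j\le J$, are distinct. On their blow-up, the class $D-\eta\sum E_j$ has negative top self-intersection, so it is not nef. Hence there is a curve $C_0\subset X_\K$ with
\[
D\cdot C_0<\eta\sum_{j=0}^J\mult_{f^j(x)}C_0 .
\]
Since $\eta<\e(D)$, it passes through at least two of these points. Let $f^{j_0}(x)$ be the first, and put $C=f^{-j_0}(C_0)$. Then $C$ contains $x$ and $f^a(x)$ for some $a\ge1$. Moreover
\begin{equation}\label{short}
D\cdot f^l(C)\le3D\cdot C_0<3\eta\sum_{j=0}^J\mult_{f^{l+j}(x)}f^l(C)
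\qquad(0\le l\le dJ).
\end{equation}
The same holds for all conjugates of $(x,C)$.

Put $W^0=\{x\}$, and obtain $W^{i+1}$ by sweeping $W^i$ with $(x,C)$. Then $W^{i+1}\supset W^i\cup f^a(W^i)$. If $W^{i+1}=W^i$, then $W^i$ contains the $f^a$-orbit of $x$, so $W^i=X_\K$ by (C). Therefore $W^d=X_\K$.

By Lemma \ref{diff}, inequality \eqref{short} and induction on $i$, we have
\[
\mult_{f^l(W^i)}G\ge\gamma-3i\eta\qquad(0\le l\le(d-i)J).
\]
For $i=d$ this says $0\ge\gamma/4$, which is absurd.
\end{proof}

The next two lemmas produce the divisors to which we apply this estimate.

\begin{lemma}\label{jets}
Let $q\ge1$ be an integer and $a>0$ a rational number with $qa<\e(D)$. Put $m=q^d$. For all large and divisible $n$, the sections of $nD$ separate $na$-jets at the $m$ coordinates of a generic point of $X^m$.
\end{lemma}

\begin{proof}
Put $l=na$ and $b=q(l+d)$. Polynomials of degree at most $b$ in $z_1,\dots,z_d$ separate $l$-jets on the grid $\Lambda=\{1,\dots,q\}^d$. Indeed, put $p(z)=\prod_{i=1}^q(z-i)$. The polynomials $z^\alpha\prod p(z_i)^{\beta_i}$ with $\alpha_i<q$ and $|\beta|\le l$ span the quotient by the $(l+1)$-st power of the ideal of $\Lambda$.

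The Seshadri constant measures asymptotic jet separation \cite[Theorem 5.1.17]{La}. At a generic point this extends from ample classes to nef and big ones by Kodaira's lemma. So for large and divisible $n$, the sections of $nD$ separate $b$-jets at some $k$-point. In local coordinates $z$ there, choose sections $s_\alpha=z^\alpha+O(|z|^{b+1})$ for $|\alpha|\le b$. Then $t^{-|\alpha|}s_\alpha(tz)\equiv z^\alpha \pmod t$. Hence the $s_\alpha$ separate $l$-jets at the $m$ points of $X(k((t)))$ with coordinates in $t\Lambda$. Jet separation is an open condition, so the lemma follows.
\end{proof}

\begin{lemma}\label{det}
Let $M$ be a line bundle on $X$. Let $\mathcal V\subset H^0(X,M)$ be a subspace of dimension $R=m\binom{l+d}{d}$ that maps isomorphically onto the $l$-jets at a generic $m$-tuple of points. Then there is an effective divisor
\[
\Phi\sim_\Q\frac Rm\Big(M+\frac l{d+1}K_X\Big)^{\boxplus m}
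\]
on $X^m$ with the following property. If $s_1,\dots,s_R$ is a basis of $\mathcal V$ and $s_i$ vanishes to order at least $o_i$ at each of $y_1,\dots,y_m$, then
\[
\mult_{(y_1,\dots,y_m)}\Phi\ge\max\Big\{\sum_i\max(o_i-l,0),\ \sum_io_i-\frac{dl}{d+1}R\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the divisor of the determinant of the evaluation map from $\mathcal V$ to the sum of the $m$ pull-backs of the bundle of $l$-jets of $M$. The jet bundle has graded pieces $M\otimes\operatorname{Sym}^i\Omega_X$ for $0\le i\le l$. The mean of $|\alpha|$ over the multi-indices with $|\alpha|\le l$ is $dl/(d+1)$. This gives the class of $\Phi$.

Locally, the entries of the matrix are the derivatives $\partial^\alpha s_i$ on the various factors. Such an entry vanishes to order at least $\max(o_i-|\alpha|,0)$. Expanding the determinant gives both bounds.
\end{proof}

\section{Primitive maps of dynamical degree one}

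The following proposition is the first step toward Theorem \ref{main}.

\begin{proposition}\label{primitive}
Suppose that $f$ is primitive, $\l_1(f)=1$ and $k(X)^f=k$. Then $((f^n)^*L\cdot L^{d-1})$ is bounded, and so $f$ has property {\rm(D)}.
\end{proposition}

To prove it we need a polarization that is almost invariant and also controls the canonical class in Lemma \ref{det}.

\begin{lemma}\label{polar}
Let $f$ be as in Proposition \ref{primitive} and let $J\ge1$. After replacing $X$ by a smooth projective model, there is a nef and big $H\in\Pic(X)_\Q$ such that:
\begin{enumerate}
\item $(f^j)^*H\le3H$ for $|j|\le J$;
\item $\e(H)>2$ and $(H^d)\le(2\cdot3^dd)^d$;
\item for rational $0\le s\le\frac1{d+1}$ and any effective $G\sim_\Q(H+sK_X)^{\boxplus m}$ on $X^m$, there is an effective $G'\sim_\Q2H^{\boxplus m}$ that agrees with $G$ on $U^m$ for some non-empty open $U\subset X$.
\end{enumerate}
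\end{lemma}

\begin{proof}
\emph{Step 1: averaging.} Put $L_i=(f^i)^*L$ for $i\in\Z$. By log concavity, $\l_1(f^{-1})=\l_{d-1}(f)=1$. So Siu's inequality gives $L_i\le c_iL$, with $c_i$ growing subexponentially in $|i|$. Choose a rational $t\in(0,1)$ with $t^{-J}\le3/2$, and put $D=\sum_{|i|\le I}t^{|i|}L_i$. If $I$ is large, then for $|j|\le J$ we have
\[
(f^j)^*D\le\frac32D+\frac32\sum_{I<|i|\le I+J}t^{|i|}c_iL\le2D .
\]
Pass to a smooth model carrying $D$. There $D$ is semiample and big.

\emph{Step 2: adding the canonical class.} Let $u_0$ be the least $u\ge0$ such that $K_X+uD$ is pseudo-effective. If $u_0>0$, choose a rational $u\in(2u_0,3u_0)$. If $u_0=0$, choose a rational $u>0$ such that $K_X+uD$ has volume at most $1$. This is possible because $f$ has infinite order, so that $X$ is not of general type. In both cases $K_X+\frac u2D$ is big.

The class $uD$ is represented by a klt boundary, so the section ring of $K_X+uD$ is finitely generated \cite[Corollary 1.1.2]{BCHM}. This ring does not change on higher models. Hence on every sufficiently high smooth model we can write
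\[
K_X+uD\sim_\Q P+N,
\]
where $P$ is semiample and big, $N$ is effective, and $nN$ is the fixed part of $|n(P+N)|$ for divisible $n$. The class $P$ does not depend on the model.

On a model that also resolves $f^j$, where $|j|\le J$, the ramification formula gives
\[
(f^j)^*P\le K_X+u(f^j)^*D\le K_X+2uD\le3(K_X+uD).
\]
Since $(f^j)^*P$ is semiample, an effective divisor representing the difference of the outer terms contains $3N$. Thus $(f^j)^*P\le3P$.

\emph{Step 3: normalizing.} We claim that $\e(P)\le2(d+1)$. If $u_0=0$, this follows from $(P^d)\le1$. Suppose $u_0>0$, and let $0<a<\e(P)$ be rational. Lemmas \ref{jets} and \ref{det} with $m=1$ give $P+\frac a{d+1}K_X\ge0$. Hence $(1+\frac a{d+1})K_X+uD\ge0$. So $1+\frac a{d+1}\le u/u_0<3$, which proves the claim.

Choose a rational $\rho$ with $\e(P)/3<\rho<\e(P)/2$, and put $H=P/\rho$. Then (1) holds, and (2) follows from Lemma \ref{gap}. For (3), note that $\rho<d+1$, so
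\[
H+sK_X\le H+sP+sN\le2H+sN .
\]
For large rational $c$, the class $c(P+N)-(2H+sN)$ is the sum of a semiample class and $(c-s)N$. Hence every member of $|n(2H+sN)|$ contains $nsN$, for divisible $n$. By the K\"unneth formula, the same is true on $X^m$ for the pull-backs of $N$. We obtain $G'$ by adding to $G$ the pull-backs of an effective representative of $H+sN-sK_X$, and then removing the pull-backs of $sN$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{primitive}]
Write $F$ for the diagonal action of $f$ on a power of $X$.

\begin{claim}\label{power}
For some $m$, there is a non-constant $F$-invariant rational function on $X^m$.
\end{claim}

\begin{proof}[Proof of Claim \ref{power}]
We first fix constants that depend only on $d$. Put $v=(2\cdot3^dd)^{2d}/(d!)^2$. Choose a rational $\delta\in(0,1)$ with $2d\,v\delta<\frac1{2(2d)!}$. Put $\beta=\frac\delta{6(d+1)}$, choose an integer $q\ge2/\beta$, and put $m=q^{2d}$.

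Suppose that $k(X^m)^F=k$. Let $J$ be arbitrary, and apply Lemma \ref{polar} with $mdJ$ in place of $J$. Put $A=H^{\boxplus2}$. Below, $n$ is large and divisible.

\emph{Step 1: a divisor singular along the diagonal.} By Lemma \ref{jets}, the sections of $nH$ separate $n$-jets at two generic points. Apply Lemma \ref{det} to a suitable subspace of dimension $2b$, where $b=\binom{n+d}d$. At a point $z\in X$, take a basis adapted to the filtration by order of vanishing. At most $\binom{i+d-1}{d-1}$ of its elements have order $i$. So the sum of the orders is at least $\frac{dn}{d+1}b+nb$. The determinant therefore has multiplicity at least
\[
\frac{dn}{d+1}b+nb-\frac{dn}{d+1}\cdot2b=\frac{nb}{d+1}
\]
at $(z,z)$. Its class is $nb(H+\frac1{d+1}K_X)^{\boxplus2}$. By Lemma \ref{polar}(3), there is an effective $\Theta\sim_\Q2A$ of multiplicity at least $\frac1{d+1}$ along the diagonal.

Let $0\le j\le mdJ$. Pull back $\Theta$ by $f^j\times\mathrm{id}$ and use Lemma \ref{polar}(1). We obtain an effective $\Theta_j\sim_\Q A$ of multiplicity at least $\frac1{6(d+1)}$ along the graph $\Gamma_j$ of $f^j$.

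\emph{Step 2: one divisor for all the graphs.} By Lemma \ref{jets} on $X\times X$, some subspace $\mathcal V\subset H^0(nA)$ maps isomorphically onto the $(n/q)$-jets at $m$ generic points. Its dimension is
\[
R=q^{2d}\binom{n/q+2d}{2d}\ge\frac{n^{2d}}{(2d)!}.
\]
The sections of $nA$ whose divisor contains $n\delta\Theta_j$ form a subspace of codimension
\[
h^0(nA)-h^0(n(1-\delta)A)\le(2d\,v\delta+o(1))n^{2d}\le R/2 .
\]
So for each $j$, the space $\mathcal V$ has a basis at least half of whose elements vanish to order at least $n\beta$ along $\Gamma_j$.

The divisor $\Phi$ on $(X\times X)^m$ given by Lemma \ref{det} does not depend on $j$. Along each $\Gamma_j^m$ it has multiplicity at least $\frac R2(n\beta-\frac nq)\ge Rn\beta/4$. Its class is
\[
\frac{Rn}m\Big(H+\frac1{q(2d+1)}K_X\Big)^{\boxplus2m}.
\]
By Lemma \ref{polar}(3), there is an effective $\Q$-divisor over $k$ in the class $H^{\boxplus2m}$ with multiplicity at least $m\beta/8$ along every $\Gamma_j^m$.

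\emph{Step 3: the zero estimate.} Identify $(X\times X)^m$ with $X^m\times X^m$. Restrict the last divisor to $\{x\}\times X^m$, where $x\in X^m(\K)$ is generic. We get an effective $G\sim_\Q H^{\boxplus m}$ with multiplicity at least $\min(1,m\beta/8)$ at $F^j(x)$ for $0\le j\le mdJ$. The top self-intersection of $H^{\boxplus m}$ is bounded in terms of $d$. So Lemma \ref{zero} for $(X^m,F)$ bounds $J$ in terms of $d$. This is a contradiction.
\end{proof}

After permuting the factors, we have an invariant function $u(x,y)$ on $X\times Y$, with $Y=X^{m-1}$, which depends on $x$. Consider the $k$-derivations of $k(X)$ which, extended by zero on $k(Y)$, kill $u$. Their field of constants is $f^*$-stable. It contains the non-constant functions $u(\cdot,y)$ for general $y\in Y(k)$. By primitivity it has transcendence degree $d$, so the only such derivation is zero.

Thus the $d$ partial derivatives of $u$ in the $X$-directions are linearly independent over $k(X)$. It follows that, for generic $(y_1,\dots,y_d)\in Y^d(\K)$, the map
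\[
\psi=(u(\cdot,y_1),\dots,u(\cdot,y_d))\colon X_\K\dashrightarrow(\P^1)^d
\]
is generically finite. So $M=\psi^*\mathcal O(1,\dots,1)$ is big, and $L\le cM$ for some $c$. Since $u(f^n(x),y_i)=u(x,F^{-n}(y_i))$, the map $\psi\circ f^n$ is conjugate to $\psi$ under $\Aut(\K/k)$. Therefore
\[
((f^n)^*L\cdot L^{d-1})\le c((f^n)^*M\cdot L^{d-1})=c(M\cdot L^{d-1}).
\]
Property (D) follows from Lemma \ref{bounded}.
\end{proof}

\section{Threefolds fibered in surfaces}

On the geometric generic fiber of a quotient, $f$ induces a \emph{semilinear} birational map, that is, one which acts on the ground field by an automorphism. These are twisted maps in the sense of Abboud and Xie \cite{AX}. Over an algebraically closed field, semilinear isomorphisms preserve intersection numbers.

Let $f$ be a semilinear birational self-map of a smooth projective surface $S$ over an algebraically closed field. A \emph{singular segment} is a sequence $x_0,\dots,x_n$ with $x_0\in I_{f^{-1}}$ and $x_n\in I_f$, such that $x_j\notin I_f$ and $x_{j+1}=f(x_j)$ for $j<n$. In a shortest one the points are distinct, and $f$ is a local isomorphism at $x_0,\dots,x_{n-1}$. We call $f$ \emph{stable} if it has no singular segment. Then no iterate contracts a curve into $I_f$, so $(f^n)^*=(f^*)^n$ on $\NS(S)_\R$ for $n\ge0$.

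The argument of Diller and Favre \cite[Theorem 0.1]{DF} carries over to this setting.

\begin{lemma}\label{stable}
The map $f$ is stable on some smooth projective model of $S$.
\end{lemma}

\begin{proof}
Let $p_1,p_2\colon\Gamma\to S$ be the minimal resolution of $f=p_2p_1^{-1}$. Choose the model $S$ so that the difference of Picard numbers $\rho(\Gamma)-\rho(S)$ is minimal. Suppose $x_0,\dots,x_n$ is a shortest singular segment, and blow up these $n+1$ points. The map $p_1$ factors through the blow-up of $x_n$, and $p_2$ factors through that of $x_0$. So the new map is resolved by blowing up only $n$ points of $\Gamma$. This contradicts minimality.
\end{proof}

\begin{definition}\label{painleve}
We say that $(X,f)$ is of \emph{Painlev\'e type} if we are given an automorphism $g$ of infinite order of a smooth projective curve $B$, a non-empty open $B^\circ\subset B$, and a smooth projective morphism $\pi\colon X\to B^\circ$ with $\pi f=g\pi$, such that:
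\begin{enumerate}
\item the fibers of $\pi$ are rational surfaces;
\item $f$ is an isomorphism from $\pi^{-1}(B^\circ\cap g^{-1}B^\circ)$ onto $\pi^{-1}(gB^\circ\cap B^\circ)$;
\item $\deg_\pi(f^n)$ grows quadratically.
\end{enumerate}
\end{definition}

\begin{proposition}\label{dichotomy}
Suppose that $1\le\dim X\le3$, $\l_1(f)=1$ and $k(X)^f=k$. Then $f$ has property {\rm(D)}, or $(X,f)$ has a birational model of Painlev\'e type.
\end{proposition}

\begin{proof}
We use induction on $\dim X$. Proposition \ref{primitive} treats the primitive case. A quotient of positive dimension again has no non-constant invariant function, and it has $\l_1=1$ by the product formula \cite{Da}. So proper quotients have property (D) by induction. By Lemma \ref{bounded}, we may now assume the following: $\dim X=3$, there is no two-dimensional quotient, and there is a quotient $\pi\colon(X,f)\dashrightarrow(B,g)$ onto a curve with $\deg_\pi(f^n)$ unbounded. The automorphism $g$ has infinite order.

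Put $E=k(B)$, and extend $g^*$ to $\overline E$. Then $f$ and the elements of $\Gal(\overline E/E)$ act as semilinear birational maps of the geometric generic fiber $S$. Let $\mathcal G$ be the group they generate. In this proof we use real numerical classes on models of $S$, identified with their pull-backs.

\emph{Step 1: an invariant class.} Choose $S$ as in Lemma \ref{stable}. The sequence $\deg_\pi(f^n)$ is bounded by a multiple of $((f^n)^*L\cdot L^2)$. So $f^*$ has spectral radius $1$ on $\NS(S)_\R$. It preserves the nef cone, and by the Perron--Frobenius theorem it fixes a non-zero nef class $\theta$. On the resolution of $f$ we have $p_2^*\theta=p_1^*\theta+e$, with $e$ exceptional for $p_1$. Comparing squares gives $e=0$. So $\theta$ is fixed by $f$ as a class on all higher models as well.

The numbers $(\theta\cdot(f^n)^*L)$ are constant. Let $\theta'$ be any nef class with the same property. Then $\theta+\theta'$ is not big, since $\deg_\pi(f^n)$ is unbounded. By the Hodge index theorem, $\theta^2=0$ and $\theta'$ is proportional to $\theta$. This applies to the Galois conjugates of $\theta$, because the classes $(f^n)^*L$ are defined over $E$. These conjugates have the same degree against $L$. So $\mathcal G$ fixes $\theta$.

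It follows that $\theta$ is not proportional to the fiber class of a fibration of a model of $S$ over a curve. Otherwise $\mathcal G$ would preserve the function field of that curve, and its Galois invariants would define a two-dimensional quotient of $f$.

\emph{Step 2: a regular model.} Contract $(-1)$-curves orthogonal to $\theta$ until none is left. Suppose some element of $\mathcal G$ is not regular on the resulting surface $S$. In its minimal resolution $p_1,p_2\colon\Gamma\to S$, the last exceptional curve $e$ of $p_1$ is not contracted by $p_2$. The curve $C=p_2(e)$ satisfies
\[
K_S\cdot C\le K_\Gamma\cdot e=-1,\qquad \theta\cdot C=p_1^*\theta\cdot e=0.
\]
By the Hodge index theorem, $C^2\le0$. If $C^2<0$, then $C$ is a $(-1)$-curve, which we have excluded. If $C^2=0$, then $C$ is a fiber of a ruling and is proportional to $\theta$, contrary to Step 1.

So $\mathcal G$ acts regularly. By Galois descent, $S$ comes from a smooth projective surface over $E$ on which $f$ is a semilinear automorphism. The isometry $f^*$ of $\NS(S)_\R$ has spectral radius $1$ and unbounded powers. It is therefore parabolic, and its powers grow quadratically.

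\emph{Step 3: rationality.} If $S$ were not rational, some model would carry a non-zero semiample class fixed by $f$. For an irrational ruled surface, take the fiber class of the Albanese map. In positive Kodaira dimension, take the canonical class of the minimal model. In Kodaira dimension zero, $f$ acts on the N\'eron--Severi lattice of the minimal model as a parabolic isometry. It then fixes a non-zero rational nef class of square zero, and on such a surface this class is proportional to the fiber class of an elliptic fibration. Each case contradicts Step 1.

Spreading out over an open subset of $B$ gives a model of Painlev\'e type.
\end{proof}

Maps of Painlev\'e type are handled by an arithmetic argument.

\begin{proposition}\label{arith}
Let $(X,f)$ be of Painlev\'e type over $\QQ$, and let $U\subset X$ be open and non-empty. Then there is $x\in X(\QQ)$ with $O_f(x)\subset U$ and $\dim\overline{O_f(x)}\ge2$.
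\end{proposition}

We prepare two lemmas and recall an approximation theorem.

\begin{lemma}\label{periods}
Let $\varphi$ be an automorphism of a smooth projective rational surface $S$ over $\FF$, where $p\ge5$. Suppose that the degrees of $\varphi^n$ grow quadratically. Then for every large prime $\ell$, some point of $S(\FF)$ has period divisible by $\ell$.
\end{lemma}

\begin{proof}
By Gizatullin's theorem (\cite{Gi}, see also \cite[Appendix]{CGL}), $\varphi$ preserves a genus one fibration $S\to C$. Its general fiber is smooth because $p\ge5$. Everything is defined over a finite field. So, replacing $\varphi$ by an iterate, we may assume that it acts trivially on $C$, and that it acts on the generic fiber as the translation by a section $s$ of the Jacobian fibration. Since $\varphi$ has infinite order, $s$ is not torsion. Let $O$ be the zero section. By Northcott's theorem over a global function field, $(\ell s\cdot O)\to\infty$ as $\ell\to\infty$.

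Let $\Sigma\subset C$ be the finite set of points over which $S$ has a singular fiber or $s$ meets $O$. Each $s(c)$ is a torsion point of the fiber of the N\'eron model. Let $\ell\ne p$ be a prime that does not divide the order of $s(c)$ for any $c\in\Sigma$. Multiplication by $\ell$ is \'etale on the N\'eron model. So the points of $\Sigma$ contribute exactly $(s\cdot O)$ to $(\ell s\cdot O)$. For large $\ell$ there is therefore a point $c\notin\Sigma$ with $\ell s(c)=0$. The points of the fiber $S_c$ have period $\ell$.
\end{proof}

\begin{lemma}\label{kummer}
Let $G$ be $\G_a$, $\G_m$ or an elliptic curve over a number field $K$, and let $\xi\in G(K)$ be non-torsion. For every large prime $\ell$ there is a finite Galois extension $K^{(\ell)}/K$ with the following property. If $K'/K$ is finite and linearly disjoint from $K^{(\ell)}$, and $\phi\colon G'\to G$ is an isogeny of connected groups over $K'$ with $\xi\in\phi(G'(K'))$, then $\ell\nmid\deg\phi$.
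\end{lemma}

\begin{proof}
Consider pairs $(\psi,\xi'')$ over $\overline K$, where $\psi\colon G''\to G$ is an isogeny of connected groups with non-trivial kernel killed by $\ell$, and $\psi(\xi'')=\xi$. Their isomorphism classes form a finite Galois set $\mathcal S_\ell$. Such a pair has no non-trivial automorphism, so a fixed class is defined over $K$.

For large $\ell$ there is no fixed class. For $\G_a$, the set $\mathcal S_\ell$ is empty. For $\G_m$, the element $\xi$ is an $\ell$-th power in $K$ for only finitely many $\ell$. For an elliptic curve, Shafarevich's theorem leaves finitely many possibilities for $G''$ over $K$. So the positive canonical height $\hat h(\xi'')=\hat h(\xi)/\deg\psi$ is bounded away from zero, which bounds $\ell$.

Let $K^{(\ell)}$ be the field cut out by the action on $\mathcal S_\ell$. Then $\Gal(\overline K/K')$ has no fixed class either. If $\ell$ divided $\deg\phi$, the isogeny $G'/\ell(\ker\phi)\to G$ would give one.
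\end{proof}

We use Moret-Bailly's theorem in the following form \cite[Proposition 2.1]{HST}.
\begin{enumerate}
\item[(MB)] Let $S$ be a smooth geometrically irreducible variety over a number field $K$, and let $K_1/K$ be a finite Galois extension. Fix embeddings $K\subset\C_{p_i}$ for finitely many distinct primes $p_i$, and non-empty open sets $V_i\subset S(\C_{p_i})$. Then there are a finite extension $K'/K$ linearly disjoint from $K_1$, a point $x\in S(K')$, and $K$-embeddings $K'\subset\C_{p_i}$ that carry $x$ into $V_i$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{arith}]
Since $g$ has infinite order, there is a $g$-stable open subset $G\subset B$ which is $\G_a$, $\G_m$ or an elliptic curve, and on which $g$ is the translation by a non-torsion point $\tau$. We write $G$ additively, and we may assume $B^\circ\subset G$. Let $K$ be a number field over which all the data, including $U$, are defined.

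\emph{Step 1: choice of a fiber.} Take $n_0$ and $V\subset U(\C_{p'})$ as in (B). Fix an embedding $K\subset\C_p$, where $p\ge5$ and $p\neq p'$, such that $G$, $\tau$, $B^\circ$, $\pi$, $L$ and the isomorphism in Definition \ref{painleve}(2) have good reduction. Bars will denote reduction at this place. Let $N$ be the order of $\bar\tau$. All but finitely many $\bar b\in G(\FF)$ satisfy $\bar b+\Z\bar\tau\subset B^\circ(\FF)$. Fix one that does.

By (MB) on $G$, after enlarging $K$ and extending the two embeddings, there is a point $b\in G(K)$ that reduces to $\bar b$ and lies in the open set $\pi(V)$. From now on $K$ is fixed.

The map $\bar f^N$ is an automorphism of the rational surface $\bar X_{\bar b}$. Intersection numbers are constant in flat families, so its $n$-th iterate has degree $\deg_\pi(f^{Nn})$. Hence Lemma \ref{periods} applies.

\emph{Step 2: choice of a point.} Choose a prime $\ell\nmid n_0Np$ that is large enough for Lemma \ref{periods}, and for Lemma \ref{kummer} with $\xi=n_0\tau$. Choose $\bar x\in\bar X_{\bar b}(\FF)$ whose period under $\bar f$ is divisible by $\ell$. By (MB) on $X_b$, there are an extension $K'$ linearly disjoint from $K^{(\ell)}$ and a point $x\in X_b(K')$ that reduces to $\bar x$ and lies in $V$. Then $O_f(x)\subset U$. The closure $Z$ of $O_{f^{n_0}}(x)$ is geometrically irreducible, is defined over $K'$, and dominates $B$.

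\emph{Step 3: $Z$ is not a curve.} Suppose it is. Let $G'$ be the preimage of $G$ in the smooth projective model of $Z$. The map $f^{n_0}$ induces an automorphism of $G'$ that covers the translation by $n_0\tau$. The branch locus of $G'\to G$ is finite and stable under this translation, so it is empty.

Choose $x'\in O_{f^{n_0}}(x)$ in the smooth locus of $Z$. With $x'$ as origin, the \'etale cover $\phi=\pi-\pi(x')\colon G'\to G$ is an isogeny of connected groups over $K'$. Its deck transformations are translations. So $f^{n_0}$ is the translation by a point $\tau'\in G'(K')$ with $\phi(\tau')=n_0\tau$. By Lemma \ref{kummer}, $\ell\nmid\deg\phi$.

The point $N\tau$ lies in the kernel of reduction, so $p^jN\tau\to0$ in $G(\C_p)$ as $j\to\infty$. Multiplication by $\deg\phi$ on $G'$ factors through $\phi$. Hence $p^jN(\deg\phi)\tau'\to0$, which means that
\[
f^{\,n_0N(\deg\phi)p^j}(x')\longrightarrow x'\quad\text{in }X(\C_p).
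\]
By the choice of $\bar b$, reduction commutes with $f$ along the orbit of $x$. So the period of $\bar x'$, which equals that of $\bar x$, divides $n_0N(\deg\phi)p^j$ for large $j$. This is impossible, because the period is divisible by $\ell$.
\end{proof}

\section{Zariski dense orbit conjecture for birational maps of threefolds}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $k(X)^f=k$ and $d=\dim X\ge1$. The assertion is birationally invariant, and it holds under property (D). By Proposition \ref{dichotomy}, two cases remain:
\begin{enumerate}
\item[(i)] $(X,f)$ is of Painlev\'e type;
\item[(ii)] $\l_1(f)>\mu:=\max\{1,\l_3(f)\}$.
\end{enumerate}
Let $U$ be a small affine open subset. By (A), it suffices to find an orbit in $U$ whose closure has dimension at least $d-1$.

Spread out all the data over $T=\Spec R$, where $R\subset k$ is a finitely generated $\QQ$-algebra. We may assume that the model $\mathcal U$ of $U$ is affine and smooth over $T$, with geometrically irreducible fibers, and that $f$ is an open immersion on it. We first find $t\in T(\QQ)$ and $x_0\in U_t(\QQ)$ such that
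\begin{equation}\label{special}
O_{f_t}(x_0)\subset U_t,\qquad\dim\overline{O_{f_t}(x_0)}\ge d-1.
\end{equation}

In case (i), choose $t$ so that $g_t$ has infinite order. This is elementary for $\G_a$ and $\G_m$, and it is N\'eron's specialization theorem for an elliptic curve. By Definition \ref{painleve}(2) and flatness, the numbers $\deg_\pi(f^n)$ do not change under specialization. So $(X_t,f_t)$ is of Painlev\'e type, and Proposition \ref{arith} gives $x_0$.

In case (ii), we follow \cite[Section 4]{MX}. Dynamical degrees are Zariski lower semicontinuous in families \cite{X24}. So for general $t$ we have $\l_1(f_t)>\mu\ge\l_3(f_t)$. By \cite[Theorem 3.1]{MX}, applied to the quasi-projective variety $U_t$, there is a point $x_0$ with orbit in $U_t$ and $\alpha_{f_t}(x_0)>\mu$. This orbit is infinite. Let $W\ni x_0$ be a component of its closure, of period $m$ and codimension $c$. If $c\ge2$, then \cite[Proposition 3.11]{JSXZ}, \cite[Lemma 2.3]{MW} and log concavity give, in this order,
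\[
\alpha_{f_t}(x_0)^m\le\l_1(f_t^m|_W)\le\l_{1+c}(f_t)^m\le\l_3(f_t)^m .
\]
This is a contradiction, so \eqref{special} holds.

Now extend $t\colon R\to\QQ$ to a homomorphism $\mathcal O\to\QQ$, where $\mathcal O$ is a valuation ring of $k$ with residue field $\QQ$. The ring $\mathcal O$ is henselian, so $x_0$ lifts to a point $x\in\mathcal U(\mathcal O)$. By induction, $f^n(x)$ lies in $\mathcal U(\mathcal O)$ and reduces to $f_t^n(x_0)$.

Choose $d-1$ regular functions on $\mathcal U$ that satisfy no polynomial relation on the orbit of $x_0$. A relation on the orbit of $x$ could be scaled to have coefficients in $\mathcal O$ and non-zero reduction. So there is none, and $\dim\overline{O_f(x)}\ge d-1$.
\end{proof}

\begin{remark}
Bell and Ghioca \cite{BG} conjecture a statement that implies property (D) whenever $\l_1(f)=1$ and $k(X)^f=k$. In dimension three, Proposition \ref{dichotomy} gives (D) except for maps of Painlev\'e type. For those maps we obtain dense orbits, but we prove neither (D) nor the adelic density obtained in \cite{MX}.
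\end{remark}

\begin{question}
Does Conjecture \ref{conj} hold for all maps with $\l_1(f)=1$?
\end{question}

We cannot prove this in dimension four or more. Lemma \ref{bounded} and Proposition \ref{primitive} hold in every dimension. What is missing is an analogue of Section 5 for fibers and bases of larger dimension.

\section{Arithmetic degree can be equal to dynamical degree}

In this section we prove Theorem \ref{exact}. The possible obstruction, pointed out in \cite[Section 3]{MX}, is a family in which the dynamical degree drops on every algebraic fiber. We rule this out for birational maps of surfaces. See \cite{SC} for the specialization problem, and \cite{MW,X24} for height inequalities of the kind used below.

\begin{proposition}\label{nodrop}
Let $\mathcal S\to B$ be a family of projective surfaces over a curve, and let $g$ be a birational self-map of $\mathcal S$ over $B$, all defined over a number field $K$. Suppose that $g$ has first dynamical degree $\l>1$ on the geometric generic fiber $S$. Then $\l_1(g_t)=\l$ for every $t\in B(\QQ)$ whose height and whose degree over $K$ are both large enough.
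\end{proposition}

\begin{proof}
We may enlarge $K$, replace $B$ by a finite cover, and delete finitely many points of $B$. So we may assume that $\mathcal S\to B$ is smooth, that $g$ is stable on $S$, and that any finitely many given points, curves and resolutions spread out over $B$. In particular, the indeterminacy points of $g_t^{\pm1}$ are the specializations of those of $g^{\pm1}$. Also $g_t^*$ is compatible with specialization of divisor classes. Thus $\l_1(g_t)=\l$ whenever $g_t$ is stable.

Let $L$ be very ample on a compactification of $\mathcal S$, with height $h\ge1$. Let $h_B\ge1$ be a height for a divisor of degree one on the completion of $B$. For a section $p$, we write $\deg p$ for its $L$-degree.

Suppose $g_t$ is not stable, and take a shortest singular segment $x_0,\dots,x_n$. Then $x_j=p_j(t)$ and $p_n(t)=q(t)$, where $p\in I_{g^{-1}}$, $q\in I_g$ and $p_j=g^j(p)$. There are finitely many pairs $(p,q)$, so we fix one. Since $p_n\neq q$, at most $\deg p_n+\deg q$ points $t$ satisfy $p_n(t)=q(t)$, and they form a Galois stable set. If the degrees $\deg p_n$ are bounded, this bounds $[K(t):K]$. So assume that they are unbounded.

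\begin{claim}\label{maxprinciple}
There is a constant $c$, independent of $t$ and $n$, such that $h(x_j)\le c\,h_B(t)$ for $0\le j\le n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{maxprinciple}]
The bound holds for $x_0$ and $x_n$. We have $h(g^{\pm1}(x))=O(h(x))$ wherever these maps are defined. So the bound also holds within any fixed distance of the two ends.

Put $M=(g^m)^*L+(g^{-m})^*L$ on a model of $S$. Then $(M^2)\ge2((g^{2m})^*L\cdot L)$ and $(M\cdot L)=2((g^m)^*L\cdot L)$. Since $\l>1$, Siu's inequality shows that $M-3L$ is big for some $m$. Hence there is a possibly reducible curve $\Sigma\subset S$ such that
\begin{equation}\label{convex}
h(g^m(x))+h(g^{-m}(x))\ge3h(x)-O(h_B(t))
\qquad\text{for }x\in S_t\setminus\Sigma_t,
\end{equation}
and such that $M\cdot W\ge3L\cdot W$ for all curves $W\not\subset\Sigma$. Each component $W$ of $\Sigma$ is of one of three kinds.
\begin{enumerate}
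\item[(a)] It is contracted by $g^i$ for some $i\in\Z$.
\item[(b)] It is never contracted and has a finite orbit. Let $\Pi$ be the union of these orbits.
\item[(c)] It is never contracted and has an infinite orbit. Then $d_i=L\cdot g^i(W)$ satisfies $d_{i+m}+d_{i-m}\ge3d_i$ for large $i$, so it is unbounded. Fix $i$ with $d_i>2d_0$. The class $(g^i)^*L-2L$ has positive degree on $W$. Hence $h(g^i(x))\ge2h(x)-O(h_B(t))$ for $x\in W_t$, outside finitely many sections. On those sections $h(x)=O(h_B(t))$.
\end{enumerate}

Suppose first that $p\notin\Pi$. We may delete the points $t$ with $p(t)\in\Pi_t$. Since $g_t$ is a local isomorphism along the segment, no $x_j$ lies on $\Pi_t$. For the same reason, no $x_j$ far from the ends lies on a curve of kind (a). Choose $j$ with $h(x_j)$ maximal. If $j$ is near an end, we are done. Otherwise \eqref{convex} or (c) applies to $x_j$, and maximality gives $h(x_j)=O(h_B(t))$.

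Suppose now that $p$ lies on a component $W$ of $\Pi$, of period $e$. Lift $p$ to the normalization of $W$, on which $g^e$ acts by an automorphism. The degrees $\deg p_{je}$ are unbounded. So this automorphism is a translation of $\G_m$ or of an elliptic curve, and the lift of $p$ lies in that group. On each fiber, the canonical height of the group is convex along arithmetic progressions. It is comparable with $h$, up to constant factors and errors $O(h_B(t))$ \cite{Si}. The bound near the ends therefore gives the bound for all $x_{je}$, and hence for all $x_j$.
\end{proof}

Fix $j$ with $\deg p_j>c$. Only finitely many $t$ have $n<j$. For the others, the claim gives $h(p_j(t))\le c\,h_B(t)$. But $h(p_j(t))/h_B(t)\to\deg p_j$ as $h_B(t)\to\infty$. So $h_B(t)$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
If $\l_1(f)=1$, then every point of $X_f(\QQ)$ has arithmetic degree $1$, and $X_f(\QQ)$ is dense by (B). So assume $\l_1(f)>1$.

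If $\QQ(X)^f=\QQ$, the result is due to Matsuzawa and Xie. Indeed $\l_3(f)<\l_1(f)$, and \cite[Remark 4.2]{MX} gives a point with $\alpha_f(x)=\l_1(f)$ whose orbit is dense and lies in any prescribed non-empty open set. All points of this orbit have the same arithmetic degree.

Otherwise, some iterate $g=f^m$ acts trivially on the algebraic closure of $\QQ(X)^f$ in $\QQ(X)$. This field defines a quotient $X\dashrightarrow B$ with $\dim B\ge1$. By the product formula \cite{Da}, $g$ has first dynamical degree $\l_1(f)^m>1$ on the generic fiber. So this fiber is a surface and $B$ is a curve.

By Proposition \ref{nodrop}, $\l_1(g_t)=\l_1(f)^m$ for infinitely many $t\in B(\QQ)$. Again by the product formula, such a map $g_t$ has no non-constant invariant function. Apply the previous paragraph to $g_t$, with an open set on which $f$ can be iterated $m$ times. We obtain a dense set of points $x\in X_t$ that lie in $X_f(\QQ)$ and satisfy $\alpha_{f^m}(x)=\l_1(f)^m$. By \cite[Lemma 2.7]{MW}, $\alpha_f(x)=\l_1(f)$. The union of these fibers is dense in $X$.
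\end{proof}

\end{document}
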